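# Near-Optimal Fully Dynamic Minimum Cut in Weighted Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to subpolynomial factors and assuming the Strong Exponential Time Hypothesis (SETH), the cost of maintaining an exact minimum cut of a weighted $n$-vertex graph under edge insertions, deletions and weight changes. We give a randomized algorithm with $O(n\log^4 n)$ worst-case update time and, for polynomially bounded integer weights, a deterministic algorithm with $n^{1+o(1)}$ amortized update time. Under SETH, $O(n^{1-\varepsilon})$ update time is impossible, even on sparse graphs. An $\tilde O(n)$ bound was known for simple unweighted graphs [Goranci et al., SODA 2023]. For weighted graphs, the best previous bound that we know of is recomputation in $\tilde O(m)$ time.

## 1 Introduction

The *dynamic minimum cut* problem asks to keep track of a minimum cut of an undirected graph $G=(V,E)$, and of its weight $\lambda$, while the edges of $G$ change. If $G$ has $n$ vertices and $m$ edges, then a minimum cut can be recomputed after each update in $\tilde O(m)$ time [Kar00, GMW20]. Thorup [Tho07] obtained $\tilde O(\sqrt n)$ worst-case update time for unweighted graphs in which $\lambda$ is polylogarithmic. The first algorithm to beat recomputation for all values of $\lambda$ is due to Goranci et al. [GHN+23]. It handles simple unweighted graphs in $\tilde O(n)$ randomized worst-case time. For the same graphs, Kenneth-Mordoch and Krauthgamer [KK26] recently achieved $\tilde O(n^{12/13})$, and also gave a deterministic algorithm with $o(n^2)$ worst-case update time.

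**Dynamic minimum cut in weighted graphs.** In an unweighted graph an update changes each cut by at most one. In a weighted graph a single update may change $\lambda$ by any factor. Moreover, the approach of [GHN+23] contracts the graph to $\tilde O(n)$ edges without destroying its non-trivial minimum cuts, and this relies on the graph being simple and unweighted. To our knowledge, it has been open whether the exact minimum cut of a weighted graph can be maintained in $O(n^{2-\varepsilon})$ time per update for any $\varepsilon>0$, even with randomization and amortization.

**Our results.** We answer this question with an exponent that is optimal under SETH. The graph starts with no edges. An *update* sets the weight of one pair of vertices to any non-negative value, where weight zero means that there is no edge. After every update the algorithm reports $\lambda$ and one side of a minimum cut.

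**Theorem 1.1.** *For every constant $c$ there exists a randomized algorithm for the dynamic minimum cut problem in weighted graphs with $O(n\log^4 n)$ worst-case update time, and $\tilde O(n^2)$ space and initialization time. Its first $U$ answers are all correct with probability at least $1-Un^{-c}$, even if the updates depend on earlier answers.*

**Theorem 1.2.** *There exists a deterministic algorithm for the dynamic minimum cut problem with integer weights bounded by $n^{O(1)}$ that processes any $U$ updates in $(U+n)\,n^{1+o(1)}$ time.*

**Theorem 1.3.** *Assume (randomized) SETH and let $\varepsilon>0$. No algorithm with polynomial initialization time maintains $\lambda$ in $O(n^{1-\varepsilon})$ amortized time per update. This holds even if the graph always has at most $n\log^2 n$ edges, with integer weights at most $n^2$.*

Together with [KK26], Theorem 1.3 shows that weights make the problem polynomially harder under SETH.

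**Dynamic minimum cut and dynamic MSF.** Our starting point is the dynamic minimum spanning forest (MSF) algorithm of Kopelowitz, Porat and Rosenmutter [KPR18], which builds on the connectivity algorithm of Kejlberg-Rasmussen et al. [KKPT16]. They store each Euler tour in a balanced tree, the *list sum data structure* (LSDS), whose nodes hold adjacency vectors. A change to the forest is repaired by recomputing a few vectors along a path, and by sweeping the whole tree for a few coordinates. The cost depends on the length of the vectors and not on the number of edges that they summarize. They use this idea to find a lightest edge across a cut. We use it to obtain exact cut weights in a dense graph without reading its edges.

### 1.1 Algorithmic Overview

This subsection gives intuition only.

**Trees and intervals.** A cut *2-respects* a spanning tree if at most two tree edges cross it. Karger [Kar00] reduced the minimum cut problem to finding the lightest 2-respecting cut in each of $O(\log n)$ trees. Mukhopadhyay and Nanongkai [MN20] showed that $\tilde O(n)$ queries suffice for one tree, where a query asks for the total weight between two intervals of the Euler tour. See also [GMW21].

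It is not enough to choose new trees after each update, say from a sparsifier. Under the online matrix-vector conjecture [HKNS15], evaluating even one arbitrary cut of a dense graph takes $n^{2-o(1)}$ time after polynomial preprocessing. So we need trees that change slowly, and a query structure that follows their changes.

**The LSDS.** We modify the LSDS in three ways. Each leaf is a single vertex, minima are replaced by sums, and the vectors have an entry for every LSDS node. An interval query then costs $O(\log^2 n)$ time, and a change to the tree costs $O(n\log n)$ time.

**Packing trees.** Copies of each edge $e$ arrive according to a Poisson process of rate $w(e)$. We take the MSF by arrival time, remove it, and repeat $O(\log n)$ times. A short potential argument shows that a minimum cut 2-respects one of these trees. The construction needs no estimate of $\lambda$, and an update changes only $O(\log^2 n)$ tree edges, however much it changes $\lambda$.

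**The deterministic algorithm.** Here we keep a single LSDS, on the Euler tour of a tree cut sparsifier. Every light cut consists of few intervals of this tour. After each update we use the LSDS to round $G$ to a sparse *guide graph*, and pack new trees in it. Most cuts of the new trees cannot be evaluated exactly, but the guide graph lets the search avoid those cuts.

### 1.2 Other Related Work

**Related work on dynamic cuts and forests.** For unweighted graphs with $\lambda\le\lambda_{\max}$, de Vos and Christiansen [dVC25] obtained $\tilde O(\lambda_{\max}^{5.5}\sqrt n)$ worst-case update time. Subpolynomial update time is known when $\lambda$ is sufficiently small [JST24, EHL26], and for $(1+o(1))$-approximation [EHL25]. Dynamic MSF itself can now be solved in randomized polylogarithmic worst-case time [MPY26].

**Related work on the techniques.** Tables indexed by pairs of tree clusters go back to Frederickson [Fre85]. Thorup and Karger [TK00] maintained tree packings through a sequence of dynamic MSFs. Peeling off forests is the sparse certificate construction of [NI92], and Janson and Sorkin [JS22] studied successive MSFs under Poisson arrivals on the complete graph. Section 2.5 is a variant of the search in [MN20, GMW21], which we prove in the form needed by both of our algorithms. The guide graph follows Li's static algorithm [Li21], which preserves structured cuts by rounding and adds a second graph to keep all other cuts heavy. Our rounding must do this without reading the edges.

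### 1.3 Organization

Section 2 proves Theorem 1.1 and Section 3 proves Theorem 1.2. The proof of Theorem 1.3 is independent of both and is deferred to Section 5.

## 2 Randomized Dynamic Minimum Cut – Proof of Theorem 1.1

### 2.1 Preliminaries

Arithmetic on weights takes constant time. For $X,Y\subseteq V$ let $w(X,Y)=\sum_{x\in X,\,y\in Y}w(x,y)$ and $w(X)=w(X,V\setminus X)$. The latter function is submodular:
$$w(X\cap Y)+w(X\cup Y)\le w(X)+w(Y).$$
We fix a root vertex $r$. A *cut* is a non-empty set $S\subseteq V\setminus\{r\}$.

To handle adaptive updates we use the standard device of making the answer unique. Name the vertices $1,\dots,n$. The *canonical cut* minimizes $(w(S),|S|,\min S)$ lexicographically. If $S$ and $S'$ both attain the minimum then they intersect. By submodularity $S\cap S'$ is then a minimum cut, and minimality of the size gives $S=S'$.

An Euler tour of a tree is a cyclic sequence containing each edge once in each direction, and one *principal copy* of each vertex, placed at a moment when the tour visits that vertex. We store it as a list. The principal copies of the vertices of $V$, in order, form the *vertex list* of the tree. If the tree is rooted at $r$ and the list starts at $r$, then the set $V_e$ of vertices of $V$ below a tree edge $e$ is an interval of the vertex list. A *surgical operation* splits a list or concatenates two lists.

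**Lemma 2.1** (see [KKPT16, Lemma 2.1]). *Adding or removing a forest edge, or changing the starting point of a tour, changes the vertex lists by $O(1)$ surgical operations.*

We keep each tour in a balanced tree that counts principal copies, so these operations are identified in $O(\log n)$ time.

### 2.2 The Data Structure

**Copies and keys.** Let $k=\lceil 60\ln(10n^{c+1})\rceil$. Each edge $e$ has $k$ parallel *copies*. The $i$th copy has *key* $(\xi_1+\dots+\xi_i)/w(e)$, where the $\xi$'s are independent exponential variables of mean 1, drawn afresh whenever $w(e)$ is set.

The algorithm only compares keys, so $O(\log n)$ bits of each $\xi$ suffice. Indeed, whatever the weights, with high probability all the $\xi$'s are at least $1/\mathrm{poly}(n)$ and no two current keys are within a factor $1+1/\mathrm{poly}(n)$. We analyze exact keys.

**The forests.** The algorithm maintains forests $F_1,\dots,F_k$ that satisfy the following invariant.

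**Invariant 1.** *Let $G_1$ be the multigraph of all copies. For $1\le j\le k$, the forest $F_j$ is the MSF of $G_j$ with respect to the keys, and $G_{j+1}=G_j-F_j$.*

A forest uses at most one copy of an edge. Hence each of $G_1,\dots,G_k$ contains a copy of every edge, and each $F_j$ has the same components as $G$.

**The LSDS.** Each forest has its own LSDS. Every vertex list of the forest is stored in the leaves of a 2-3 tree, with subtree sizes. These 2-3 trees have $O(n)$ nodes in total, and each node has an id from a range of size $O(n)$. Let $L_a$ be the set of leaves below a node $a$. The node $a$ stores a vector $CAdj_a$ with
$$CAdj_a[b]=w(L_a,L_b)\qquad\text{for every node } b.$$
The sums use the true weights of all edges of $G$. The keys only determine the forests.

### 2.3 LSDS Operations

Besides surgical operations, the LSDS supports:

- `SetWeight(u,v,x)` – Set $w(u,v)$ to $x$.
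- `Sum(I,J)` – Return $w(I,J)$ for two intervals of a vertex list, given by their end positions.

**Lemma 2.2.** *There exists an implementation of the LSDS in which `SetWeight` and `Sum` cost $O(\log^2 n)$ worst-case time and a surgical operation costs $O(n\log n)$ worst-case time. It can be built in $O(n^2)$ time.*

*Proof. Operations `SetWeight` and `Sum`.* The weight $w(u,v)$ affects only entries indexed by an ancestor of $u$ and an ancestor of $v$, and there are $O(\log^2 n)$ of them. An interval is a disjoint union of $O(\log n)$ sets $L_a$, so `Sum` adds $O(\log^2 n)$ entries.

*Surgical operations.* A split or join of 2-3 trees creates or modifies $O(\log n)$ internal nodes. Every other node keeps its subtree, so entries indexed by two other nodes remain correct. We process the new and modified nodes $a$ by increasing height.

1. For each leaf $v$, set $CAdj_a[v]$ to the sum of $CAdj_{a'}[v]$ over the children $a'$ of $a$. These values are correct, since each child is unmodified or already processed.
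2. Sweep all the 2-3 trees from the bottom up. Set $CAdj_a[b]$ to the sum of $CAdj_a[b']$ over the children $b'$ of $b$.
3. For each node $b$, set $CAdj_b[a]=CAdj_a[b]$.

This takes $O(n)$ time per node $a$. To build the LSDS, process all nodes in this way, reading the values of step 1 from $w$ when $a$ is a leaf. ∎

### 2.4 Packing Trees

Consider the following *first-fit process* on a connected weighted graph with at most $n$ vertices and minimum cut $\lambda$. It starts with $k$ empty forests. Copies of edges are offered one at a time. Each copy enters the first forest in which it closes no cycle, and is discarded if there is no such forest. At all times, every component of $F_{j+1}$ lies inside a component of $F_j$.

Say that an edge *crosses* $F_j$ if its endpoints are in different components of $F_j$. Let $\kappa_j+1$ be the number of components of $F_j$. If $\kappa_j>0$ then edges of total weight at least $\lambda$ leave each component. Therefore
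$$\text{the edges crossing } F_j \text{ have total weight at least } \lambda\kappa_j/2. \tag{1}$$

For a parameter $\theta\in(0,1)$ define
$$\Psi=\sum_{j=1}^k(1-\theta)^j\kappa_j .$$
Initially $\Psi<n/\theta$. If $\Psi<(1-\theta)^j$ then $F_j$ is a spanning tree. A copy that enters $F_i$ crosses exactly $F_i,\dots,F_k$, and it lowers $\Psi$ by $(1-\theta)^i\ge\theta\sum_{j\ge i}(1-\theta)^j$. A discarded copy crosses no forest. Thus
$$\text{offering a copy of } e \text{ lowers } \Psi \text{ by at least }\ \theta\sum_{j:\ e\text{ crosses }F_j}(1-\theta)^j. \tag{2}$$

**Lemma 2.3.** *Let $G$ be connected and let $S$ be a fixed minimum cut. With probability at least $1-n^{-c}$, the cut $S$ 2-respects one of the trees of Invariant 1.*

*Proof.* View keys as times. The keys of an edge $e$ are the first $k$ arrivals of a Poisson process of rate $w(e)$. Continue these processes forever, and offer a copy at each arrival. After $i\le k$ copies of $e$ have been offered, its endpoints are connected in $F_1,\dots,F_i$. So all copies after the $k$th are discarded. Each $F_j$ is built by Kruskal's algorithm from the copies rejected by the earlier forests. Hence the process ends with the forests of Invariant 1.

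The components of the forests form a finite continuous-time Markov chain. By (2) and then (1), in every state the expected rate at which $\Psi$ decreases is at least
$$\theta\sum_j(1-\theta)^j\sum_{e\text{ crosses }F_j}w(e)\ \ge\ \frac{\theta\lambda}{2}\,\Psi .$$
It follows that $\mathbb E[\Psi(t)]\le(n/\theta)\,e^{-\theta\lambda t/2}$. Take $\theta=1/10$ and $t=2.5k/\lambda$. By Markov's inequality, the probability that some forest is not a spanning tree at time $t$ is at most
$$10n\,e^{-k/8}\,(10/9)^k\le 10n\,e^{-0.019k}.$$

The number of arrivals across $S$ by time $t$ is Poisson with mean $\lambda t=2.5k$. It is at least $3k$ with probability at most
$$e^{-2.5k}(2.5e/3)^{3k}\le e^{-0.04k}.$$
For our value of $k$, the two bounds sum to at most $10n\,e^{-k/60}\le n^{-c}$.

If neither event occurs, then all $k$ trees are complete at time $t$, and together they have fewer than $3k$ edges across $S$. One of them has at most two. ∎

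### 2.5 Searching a Tree

Let $T$ be a rooted spanning tree, with its vertices ordered so that each $V_e$ is an interval. The cuts that 2-respect $T$ are the sets $V_e$ and the symmetric differences $V_e\triangle V_f$ for $e\ne f$. Each consists of at most two intervals.

A *block* is a pair of sequences of tree edges $e_1,\dots,e_p$ and $f_1,\dots,f_{p'}$ such that:

- the edges $e_p,\dots,e_1,f_1,\dots,f_{p'}$ appear in this order on a simple path of $T$, and
- each of the two sequences lies on a root-to-leaf path.

The *cell* in row $i$ and column $j$ is the cut $S_{ij}=V_{e_i}\triangle V_{f_j}$. The *length* of the block is $p+p'$.

**Lemma 2.4.** *For every block and every non-negative weight function $w$, the matrix $w(S_{ij})$ is Monge. That is, for $i<i'$ and $j<j'$,*
$$w(S_{ij})+w(S_{i'j'})\le w(S_{ij'})+w(S_{i'j}).$$
*Moreover, $|S_{ij}|$ is strictly monotone along each row.*

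*Proof.* Let $X_i$ be the side of $T-e_i$ that does not contain $f_1$, and let $Y_j$ be the side of $T-f_j$ that does not contain $e_1$. Both sequences are strictly decreasing, every $X_i$ is disjoint from every $Y_j$, and $S_{ij}$ is $X_i\cup Y_j$ or its complement. The sets $X_i\cup Y_{j'}$ and $X_{i'}\cup Y_j$ have union $X_i\cup Y_j$ and intersection $X_{i'}\cup Y_{j'}$. Submodularity gives the inequality.

Since the $f_j$ lie on a root-to-leaf path, the root is in all of the $Y_j$ or in none of them. So within a row, either all cells are complemented or none is. ∎

The leftmost row minima of a Monge matrix move weakly to the right from one row to the next. They can be found with $O(p+p')$ evaluations and time [AKM+87], and so can the rightmost row minima.

The next lemma is stated for a general weight function $h$. In this section $h=w$.

**Lemma 2.5.** *Let $h$ be a non-negative weight function with minimum cut $\lambda_h>0$. There exists a deterministic algorithm that makes $O(n\log n)$ queries $h(I,J)$ on intervals, spends $O(n\log^2 n)$ further time, and outputs blocks of total length $O(n\log n)$. Every cut $S=V_e\triangle V_f$ with $h(S)\le1.1\lambda_h$ is a cell of one of these blocks.*

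*Proof. Overlap.* Let $x(e,f)$ be the total weight of the vertex pairs whose tree path contains both $e$ and $f$. Then
$$h(V_e\triangle V_f)=h(V_e)+h(V_f)-2x(e,f).$$
Say that $e$ is *interested* in $f$ if $x(e,f)>h(V_e)/3$. For a cut as in the statement,
$$h(V_e\triangle V_f)\le1.1\lambda_h\le h(V_f)+0.1\,h(V_e),$$
and so $x(e,f)\ge0.45\,h(V_e)$. By symmetry, $e$ and $f$ are interested in each other.

*Locating the interesting edges.* Suppose the vertices carry non-negative masses of total $d>0$. For $i=1,2$, the $i$th *tercile* is the first vertex at which the prefix mass reaches $id/3$. Any interval of mass more than $d/3$ contains a tercile.

For an edge $e$ we use two mass functions, each of total $h(V_e)$. The first gives mass $h(\{v\},V\setminus V_e)$ to each $v\in V_e$. The second gives mass $h(\{v\},V_e)$ to each $v\notin V_e$. A prefix mass takes $O(1)$ interval queries, so binary search finds all four terciles with $O(\log n)$ queries.

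Suppose $e$ is interested in $f$.

- If $f$ is above $e$, then $f$ lies on the path from the root to $e$.
- If $f$ is below $e$, then $x(e,f)$ is the mass of $V_f$ under the first function.
- Otherwise, $x(e,f)$ is the mass of $V_f$ under the second function.

In the last two cases $V_f$ contains a tercile, so $f$ lies on the path from the root to that tercile. Thus $f$ lies on one of five paths from the root that depend only on $e$.

*Forming the blocks.* Partition the edges of $T$ into heavy paths [ST83], so that a path from the root meets $O(\log n)$ of them. Let $\mathcal P(e)$ be the set of heavy paths that share an edge with one of the five paths of $e$. For distinct heavy paths $P,Q$ let
$$A_{PQ}=\{e\in P: Q\in\mathcal P(e)\}.$$
These sets have total size $O(n\log n)$ and are obtained by sorting. If $e\in P$ and $f\in Q$ are interested in each other, then $(e,f)\in A_{PQ}\times A_{QP}$.

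Consider a non-empty product of this form. Name the paths so that no edge of $Q$ is above an edge of $P$. Split $A_{PQ}$ into the edges above $Q$ and the remaining edges, which are unrelated to all edges of $Q$. Each non-empty part, suitably ordered, forms a block with $A_{QP}$.

Finally, for pairs within one heavy path, form a block from the two halves of the path and recurse on each half. This adds total length $O(n\log n)$. ∎

### 2.6 Graph Updates

*Proof of Theorem 1.1. Restoring Invariant 1.* An update deletes at most $k$ copies from $G_1$ and inserts at most $k$ copies. We handle them one at a time.

Suppose a copy is inserted into $G_j$. It stays outside $F_j$, links two trees of $F_j$, or replaces one edge of $F_j$. So the only possible change to $G_{j+1}$ is one insertion. Suppose a copy is deleted from $G_j$. If it is outside $F_j$, then it is deleted from $G_{j+1}$. Otherwise its replacement, if there is one, is deleted from $G_{j+1}$. Thus each copy causes $O(1)$ changes in each forest, and the update causes $O(k^2)$ changes in total.

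To find these changes, we keep for each $j$ a dynamic MSF structure on the simple graph that contains the smallest-key copy of each edge in $G_j$. By [KPR18, Theorem 1.2], an update to this structure costs $O(\sqrt{n\log n})$ deterministic worst-case time. We call `SetWeight` on every LSDS and apply the forest changes using Lemmas 2.1 and 2.2.

*Finding the cut.* If $G$ is disconnected, then the canonical cut is a component of $F_1$ and is found in $O(n)$ time. Otherwise, for each tree $F_j$ we rotate its list to start at $r$ and apply Lemma 2.5 with $h=w$, answering the queries by `Sum`. The *candidates* are all the cuts $V_e$, together with the leftmost and rightmost minimum of every row of every block. We output the candidate with the smallest triple $(w(S),|S|,\min S)$. The last coordinate is computed by range minimum queries on the list.

*Correctness.* First fix the sequence of updates. By Lemma 2.3, with probability at least $1-n^{-c}$ the canonical cut $S^*$ 2-respects some $F_j$. If one tree edge crosses $S^*$, then $S^*$ is a candidate. If two do, then $S^*$ is a cell by Lemma 2.5. It is a minimum of its row, and it has the smallest size among the minima of that row. By Lemma 2.4 it is the leftmost or the rightmost of them. In both cases the algorithm outputs $S^*$.

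Now consider an adaptive adversary, and fix its own random choices. Let $\sigma$ be the sequence of updates it makes when every answer is the canonical cut. This sequence does not depend on the keys, and the actual execution follows $\sigma$ until the first other answer. A union bound over $\sigma$ gives the claimed probability.

*Time cost.* The $O(k^2)$ forest changes cost $O(n\log^3 n)$ time. The search makes $O(n\log n)$ calls to `Sum` in each of the $k$ trees, which costs $O(n\log^4 n)$ time. These bounds hold for every choice of keys. ∎

## 3 Deterministic Dynamic Minimum Cut – Proof of Theorem 1.2

We may assume that $G$ is always connected. To arrange this, multiply all weights by $n$ and add 1 to the weights along a fixed path through all the vertices. A minimum cut of the new graph is a minimum cut of the old one, and the old weight is recovered by dividing by $n$ and rounding down.

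### 3.1 The Data Structure

A *tree cut sparsifier of quality $q$* is a weighted tree $T$ whose vertex set contains $V$, such that for all disjoint $X,Y\subseteq V$,
$$\mathrm{mincut}_G(X,Y)\le\mathrm{mincut}_T(X,Y)\le q\cdot\mathrm{mincut}_G(X,Y).$$

**Theorem 3.1** (van den Brand et al. [BCK+24]). *Let $G$ be an $m$-edge graph with weights in $[1,m^{O(1)}]$ that undergoes $O(m)$ edge insertions and deletions. There is a deterministic algorithm that explicitly maintains a tree cut sparsifier of quality $m^{o(1)}$ in $m^{1+o(1)}$ total time.*

We maintain this tree $T$, a dynamic tree structure [ST83] for it, and one LSDS on its vertex list. The list contains only the $n$ vertices of $V$. Let $q=n^{o(1)}$ be an integer bound on the quality.

After an update we root $T$ at $r$, start the list at $r$, and identify each vertex with its position $1,\dots,n$ in the list. Let $\mathcal L$ be the family of non-empty intervals $V_e$. It is laminar, so $|\mathcal L|\le2n$. Each member is the set of vertices of $V$ in the subtree of either a vertex of $V$ or the lowest common ancestor of two consecutive vertices. Hence $\mathcal L$ is computed from the dynamic tree and the Euler tour in $O(n\log n)$ time.

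For a cut $S$, let $z(S)$ be the number of consecutive pairs $(x,x+1)$ that $S$ separates.

**Lemma 3.2.** *Every cut $S$ is the symmetric difference of a family $\mathcal D\subseteq\mathcal L$ with $\sum_{I\in\mathcal D}w(I)\le q\,w(S)$. Consequently $z(S)\le2q\,w(S)/\lambda$.*

*Proof.* Take a minimum cut of $T$ between $S$ and $V\setminus S$. Its weight is at most $q\,w(S)$. A vertex of $V$ is in $S$ exactly when its path to $r$ contains an odd number of edges of this cut. So $S$ is the symmetric difference of their sets $V_e$. If $V_e$ is non-empty, then $e$ alone separates $V_e$ from $V\setminus V_e$ in $T$, so the weight of $e$ is at least $w(V_e)$. Dropping empty sets and cancelling repeated sets in pairs gives $\mathcal D$.

Each $I\in\mathcal D$ has $w(I)\ge\lambda$ and separates at most two consecutive pairs. This gives the bound on $z(S)$. ∎

### 3.2 Rounding the Weights

A *rectangle* of a matrix is the product of an interval of rows and an interval of columns. Roundings with polylogarithmic error on all rectangles are classical in discrepancy theory. We need one that can be evaluated locally.

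**Lemma 3.3.** *For every non-negative $n\times n$ matrix $A$ there exists a non-negative integer matrix $\tilde A$ whose sum over any rectangle differs from that of $A$ by at most $\Delta=O(\log^2 n)$. A rectangle sum of $\tilde A$ is computed deterministically from $O(\log^3 n)$ rectangle sums of $A$, in $O(\log^3 n)$ further time.*

*Proof.* Build a balanced binary tree over the rows. For a node $I$ and $0\le y\le n$, let $M_I(y)$ be the sum of $A$ over the rows of $I$ and the first $y$ columns. We define integer functions $\tilde M_I$ from the top down. At the root, $\tilde M_I(y)=\lfloor M_I(y)\rfloor$.

Let $I$ have children $I'$ and $I''$. Let $g_I$ be the piecewise linear function through the points $(M_I(y),M_{I'}(y))$, extended as a constant after the last point. Since $M_{I'}$ and $M_{I''}$ are non-decreasing and sum to $M_I$, this function is well defined and its slopes lie in $[0,1]$. Set
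$$\tilde M_{I'}(y)=\lfloor g_I(\tilde M_I(y))\rfloor,\qquad \tilde M_{I''}(y)=\tilde M_I(y)-\tilde M_{I'}(y).$$

When an integer $a$ grows by one, $\lfloor g_I(a)\rfloor$ grows by zero or one. By induction, every $\tilde M_I$ is non-decreasing and vanishes at $0$. So the entries
$$\tilde A_{xy}=\tilde M_{\{x\}}(y)-\tilde M_{\{x\}}(y-1)$$
are non-negative integers, and $\tilde M_I(y)$ is the sum of $\tilde A$ over the rows of $I$ and the first $y$ columns.

Both $g_I(a)$ and $a-g_I(a)$ are 1-Lipschitz, and they map $M_I(y)$ to $M_{I'}(y)$ and $M_{I''}(y)$, respectively. Hence the error $|\tilde M_I(y)-M_I(y)|$ grows by at most one per level, and is $O(\log n)$. A rectangle sum is a signed sum of $O(\log n)$ such values, which gives $\Delta$.

Evaluating $g_I$ takes one binary search over $y$, and computing $\tilde M_I(y)$ takes one such evaluation per ancestor of $I$. This gives the stated cost. ∎

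We take $\Delta$ to be a positive integer. The non-zero entries of $\tilde A$ in a rectangle can be listed by repeatedly halving the rectangle and discarding parts of sum zero. This uses one rectangle sum, plus $O(\log n)$ per entry listed.

### 3.3 The Guide Graph

Let $\Lambda$ be a guess for $\lambda$. The guess is *correct* if $\lambda\le\Lambda<2\lambda$. Set
$$b=100q,\qquad \eta=100b\Delta,\qquad N=b\eta,\qquad \delta=\Lambda/N .$$
Note that $N=n^{o(1)}$. Let $\tilde A$ be the rounding of the matrix $A_{xy}=w(x,y)/\delta$, whose rectangle sums are provided by the LSDS.

An interval $I\in\mathcal L$ is *light* if $w(I)\le q\Lambda$. Two vertices are in the same *group* if no light interval separates them. The group of a vertex is determined by the smallest light interval containing it, if any, so the groups are found in $\tilde O(n)$ time.

The *guide graph* $H$ is an unweighted multigraph whose vertices are the groups. For every pair $x<y$ in different groups, $H$ has $\tilde A_{xy}$ edges between the group of $x$ and the group of $y$. If $y=x+1$, it has $\eta$ additional such edges. We regard a cut of $H$ as a union of groups that avoids $r$. We write $h(S)$ for its size in $H$, and $\lambda_h$ for the minimum cut of $H$.

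**Lemma 3.4.** *For every guess, $H$ has $n^{1+o(1)}$ edges and is built in $n^{1+o(1)}$ time. If the guess is correct, then:*

1. *$0.49N\le\lambda_h\le1.06N$.*
2. *Every minimum cut $S^*$ of $G$ is a cut of $H$, with $h(S^*)\le1.1\lambda_h$.*
3. *Every cut $S$ of $H$ with $h(S)\le2N$ has $w(S)\le5\lambda$.*

*Proof. Construction.* Every pair in different groups is separated by a light interval $I$. The pairs $x<y$ separated by $I$ form at most two rectangles. The sum of $\tilde A$ over them is at most
$$w(I)/\delta+2\Delta\le qN+2\Delta.$$
We list their non-zero entries for each of the $O(n)$ light intervals, and remove repeated entries.

*Cut values.* A cut $S$ divides the list into $z(S)+1$ maximal intervals that alternate between its two sides. So the pairs $x<y$ that it separates form at most $(z(S)+1)^2/4\le z(S)^2$ rectangles. If $S$ is a cut of $H$, it follows that
$$\Big|\,h(S)-\eta\,z(S)-\frac{w(S)}{\delta}\Big|\le z(S)^2\Delta\qquad\text{and}\qquad h(S)\ge\eta\,z(S). \tag{3}$$

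Let $\ell=\lambda/\delta$. For a correct guess, $N/2<\ell\le N$, and so $b^2\Delta=N/100<0.02\ell$. If $z(S)\ge b$ then $h(S)\ge N\ge\ell$. Otherwise $h(S)\ge\ell-b^2\Delta$. Hence $\lambda_h\ge0.98\ell$.

By Lemma 3.2, a minimum cut $S^*$ is a symmetric difference of light intervals, so it is a union of groups. The same lemma gives $z(S^*)\le2q$, so $\eta\,z(S^*)\le N/50<0.04\ell$. By (3), $h(S^*)\le1.06\ell$. Since $1.06/0.98<1.1$, this proves the first two items.

If $h(S)\le2N$ then $z(S)\le2b$. By (3), $w(S)/\delta\le2N+4b^2\Delta=2.04N<5\ell$. ∎

**Lemma 3.5.** *There exists a deterministic algorithm that finds $n^{o(1)}$ spanning trees of $H$ in $n^{1+o(1)}$ time. If the guess is correct, then every minimum cut of $G$ 2-respects one of them.*

*Proof.* Let $\theta=1/(20N)$ and $R=\lceil1000\ln(n/\theta)\rceil$. Run the first-fit process of Section 2.4 on $H$, with $NR$ forests, for $R$ rounds. Each round offers one copy of every edge of $H$. Output the forests that are spanning trees. With a union-find structure for each forest, this takes $n^{1+o(1)}$ time.

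An edge that crosses a forest at the end of a round also crossed it when it was offered. By (1) and (2), each round therefore satisfies
$$\Psi_{\rm before}-\Psi_{\rm after}\ge\frac{\theta\lambda_h}{2}\,\Psi_{\rm after}.$$
Let $a=\theta\lambda_h$. For a correct guess, $0.0245\le a\le0.053$. Thus $\ln(1+a/2)\ge0.49a$ and $\ln(n/\theta)\le0.05aR$. At the end,
$$\Psi<(n/\theta)(1+a/2)^{-R}\le e^{-0.44aR}.$$
For $j\le0.41\lambda_hR$, which is less than $NR$, we have
$$(1-\theta)^j\ge e^{-1.01\theta j}\ge e^{-0.42aR}>\Psi .$$
So at least $\lfloor0.41\lambda_hR\rfloor\ge0.4\lambda_hR$ of the forests are spanning trees. Together they have at most $R\,h(S^*)\le1.1\lambda_hR$ edges across a minimum cut $S^*$. The average is less than three. ∎

### 3.4 Searching with the Guide Graph

The trees of Lemma 3.5 are unrelated to the order stored in the LSDS, so we cannot evaluate $w$ on all of their 2-respecting cuts.

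**Lemma 3.6.** *Given a spanning tree $T'$ of $H$, there exists a deterministic algorithm that outputs, in $n^{1+o(1)}$ time, at most one cut of $G$ together with its exact weight. If the guess is correct and some minimum cut of $G$ 2-respects $T'$, then it outputs a minimum cut of $G$.*

*Proof. Evaluating cuts.* Root $T'$ at the group of $r$ and number the groups in preorder. Store the edges of $H$ as points in a two-dimensional range tree, so that $h(I,J)$ takes polylogarithmic time for preorder intervals $I,J$. In a second range tree, store one point for each pair $(x,x+1)$, located at the numbers of its two groups.

For a cut $S$ that 2-respects $T'$, define
$$\hat w(S)=\begin{cases}w(S)&\text{if } z(S)\le b,\\ \infty&\text{otherwise.}\end{cases}$$
To compute $\hat w(S)$, report from the second range tree the pairs $(x,x+1)$ that $S$ separates, and stop after $b+1$ pairs. If there are at most $b$, they determine the intervals of $S$ in the LSDS list, and at most $b^2$ calls to `Sum` give $w(S)$. So an evaluation takes $n^{o(1)}$ time.

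*The search.* Apply Lemma 2.5 to $T'$ and $h$. In every block, compute the row minima of $h$ and discard each row whose minimum exceeds $2N$.

On the remaining rows, use divide and conquer. Evaluate $\hat w$ on the middle row within the current range of columns, and let $j$ be the column of the leftmost minimum. Recurse on the earlier rows with the columns up to and including $j$, and on the later rows with the columns from $j$ on. Over all blocks this takes $O(n\log^2 n)$ evaluations. Finally, evaluate $\hat w$ on every cut crossed by one tree edge. Output the cut of smallest finite value seen, if there is one.

*Correctness.* Let the guess be correct. Every remaining row has a cell with $h\le2N$. By Lemma 3.4, the minimum of $w$ in that row is at most $5\lambda$. By Lemma 3.2, every cell attaining this minimum has $z\le10q\le b$, so $\hat w=w$ on these cells. Since $\hat w\ge w$ everywhere, $\hat w$ and $w$ have the same leftmost minimum in the row.

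By Lemma 2.4, the matrix of $w$ on the remaining rows is Monge. So these leftmost minima move weakly to the right, and the recursion finds all of them.

Let $S^*$ be a minimum cut of $G$ that 2-respects $T'$. If one tree edge crosses it, then it is evaluated directly, and $\hat w(S^*)=\lambda$ since $z(S^*)\le2q$. Otherwise it is a cell, by Lemmas 3.4 and 2.5. Its row is not discarded, because $h(S^*)\le1.1\lambda_h<2N$. The minimum found in that row has weight $\lambda$. ∎

### 3.5 Graph Updates

*Proof of Theorem 1.2. Maintaining the LSDS.* Divide the updates into phases. A phase that starts with $m\ge n-1$ edges lasts for $m$ updates. At its start we initialize the algorithm of Theorem 3.1 and build the LSDS. An update is passed to that algorithm as at most one insertion and one deletion, and to the LSDS as a call to `SetWeight`. We then apply the net change of $T$ using Lemmas 2.1 and 2.2, with edge removals before edge additions.

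*Finding the cut.* After each update we try as $\Lambda$ all $O(\log n)$ powers of two between 1 and twice the total weight. For each guess that yields at least two groups, we build $H$, find the trees of Lemma 3.5, and apply Lemma 3.6 to each tree. We report the lightest cut returned. Every returned value is the exact weight of a cut of $G$, and the correct guess returns a minimum cut.

*Time cost.* During a phase $T$ changes $m^{1+o(1)}$ times, since it is maintained explicitly within that time. Each change costs $O(n\log n)$, and building the LSDS costs $O(n^2)=O(mn)$. So maintenance costs $m\,n^{1+o(1)}$ per phase. The values of $m$ sum to at most $U$ over the completed phases, and $m\le U+n$ in the last phase. Finding the cut costs $n^{1+o(1)}$ per update. The total is $(U+n)\,n^{1+o(1)}$. ∎

## 4 Conclusion

An exact minimum cut of a weighted graph can be maintained in time near-linear in the number of vertices per update, and under SETH no polynomial improvement is possible. Our worst-case algorithm is Monte Carlo. Our deterministic algorithm is amortized and requires polynomially bounded integer weights. Its only amortized step is maintaining the tree cut sparsifier and following its changes. Whether $\tilde O(n)$ deterministic worst-case update time is achievable remains open.

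## 5 A Conditional Lower Bound – Proof of Theorem 1.3

In the *orthogonal vectors* problem we are given sets $\mathcal A,\mathcal B\subseteq\{0,1\}^d$ of $t$ vectors each, and must decide whether some $\alpha\in\mathcal A$ and $\beta\in\mathcal B$ have $\langle\alpha,\beta\rangle=0$. Under SETH, for every $\gamma>0$ there is a constant $C$ such that this cannot be done in $O(t^{2-\gamma})$ time for $d=C\log t$ [Wil05]. Our reduction follows the general scheme of Abboud and Vassilevska Williams [AV14].

*Proof of Theorem 1.3.* Suppose an algorithm has $O(n^p)$ initialization time, where $p\ge2$, and $O(n^{1-\varepsilon})$ amortized update time, where $\varepsilon<1$. Split $\mathcal A$ into parts of $g=\lceil t^{1/p}\rceil$ vectors, repeating vectors to fill the last part. We treat each part $\alpha^1,\dots,\alpha^g$ separately.

*The graph.* Let $|\alpha|$ denote the number of ones in $\alpha$. Put $B=\sum_j|\alpha^j|$ and $P=B+2d+1$. The vertices are $v_0,\dots,v_g$, together with $x_i$ and $y_i$ for $1\le i\le d$. Weights of parallel edges are added.

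- For each $j$ there is a *path edge* $v_{j-1}v_j$ of weight $P+|\alpha^j|$.
- Whenever $\alpha^j_i=1$, there are edges $v_{j-1}x_i$ and $v_jy_i$ of weight 1.
- The current vector $\beta\in\mathcal B$ is encoded by *ties* of weight $2P$. If $\beta_i=0$, we tie $x_i$ to $v_0$ and $y_i$ to $v_g$. If $\beta_i=1$, we tie $x_i$ to $v_g$ and $y_i$ to $v_0$.

Moving from one vector $\beta$ to the next takes $O(d)$ updates. The graph has $n=\Theta(g)$ vertices. Both its number of edges and its largest weight are $O(gd)=O(n\log n)$.

*The minimum cut.* The path edges and the ties form a spanning tree. A cut that crosses a tie, or two path edges, has weight at least $2P$.

Consider the cut whose only tree edge is $v_{j-1}v_j$. It separates $x_i$ from $y_i$ for every $i$. For $j'\ne j$, the vertices $v_{j'-1}$ and $v_{j'}$ are on the same side, so each one in $\alpha^{j'}$ contributes exactly one crossing unit edge. A one in position $i$ of $\alpha^j$ contributes two crossing unit edges if $\beta_i=1$, and none otherwise. The weight of this cut is therefore $P+B+2\langle\alpha^j,\beta\rangle<2P$. Hence
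$$\lambda=P+B+2\min_j\langle\alpha^j,\beta\rangle ,$$
and $\lambda$ tells us whether $\beta$ is orthogonal to a vector of the part.

*Time cost.* There are $O(t/g)$ parts, and each needs $O(td)$ updates. If the algorithm is randomized, we run $O(\log t)$ independent copies and take majorities. The total time is
$$\tilde O\big((t/g)\,(g^p+t\,g^{1-\varepsilon})\big)=\tilde O\big(t^{2-\varepsilon/p}\big)$$
for every constant $C$, which contradicts SETH. ∎
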